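# Full exceptional collections on smooth Schubert varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth Schubert variety in a complex flag variety $G/P$ has a full exceptional collection. In particular, all of Mihai's odd symplectic Grassmannians and flag manifolds have one. The main tool is a criterion that produces full exceptional collections from a torus action alone. It also gives a short new proof for $G/P$ itself. We further show that these varieties have generically semisimple big quantum cohomology, so both conditions in the first part of Dubrovin's conjecture hold for them.

## 1. Introduction

We work over $\mathbb C$. We write $D(X)$ for the bounded derived category of coherent sheaves, and all functors are derived. An object $E$ is *exceptional* if $\operatorname{RHom}(E,E)=\mathbb C$. A *full exceptional collection* is a sequence of exceptional objects that generates $D(X)$ and has $\operatorname{RHom}(E,E')=0$ whenever $E$ comes after $E'$.

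Mihai [Mi] introduced the varieties of flags that are isotropic for a skew form of maximal rank on $\mathbb C^{2n+1}$. The basic ones are the odd symplectic Grassmannians $\mathrm{IGr}(k,2n+1)$. They are smooth Schubert varieties for $\mathrm{Sp}_{2n+2}$. They are generally not homogeneous, but he argued that they behave like homogeneous varieties. The existence of full exceptional collections has become a main test of this principle [GPPS, Ca]. It is also a case of Lunts's conjecture that cellular varieties have full exceptional collections (see the introduction of [Gu]).

To my knowledge, the best previous results are the following.

* Samokhin and van der Kallen [SvdK] constructed full exceptional collections on all $G/P$, even over $\mathbb Z$, using highest weight structures on representations of a Borel subgroup. Earlier work includes [Ka, KP].
* Apart from the homogeneous cases $k=1$ and $k=n+1$, full exceptional collections on $\mathrm{IGr}(k,2n+1)$ were known for $k=2$ ([Ku, Pe]), for $\mathrm{IGr}(3,7)$ (Fonarev [Fo]) and for $\mathrm{IGr}(3,9)$ (Cattani [Ca]).

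**Theorem A.** *Let $G$ be a complex semisimple group and $P$ a parabolic subgroup. Every smooth Schubert variety in $G/P$ has a full exceptional collection. In particular, so does every odd symplectic Grassmannian and every odd symplectic flag manifold.*

For simply laced $G$ this can also be deduced from [SvdK] and the fibration argument of §6. In general it cannot, and we use a method that does not need homogeneity.

Let a torus $T$ act on a smooth connected projective variety $X$ with finitely many fixed points. The weights of the spaces $T_pX$, for $p\in X^T$, define finitely many hyperplanes in the space of cocharacters. A cocharacter $\sigma$ is *generic* if it lies on none of them. For generic $\sigma$ put
$$C_p^\sigma=\{x:\lim_{t\to0}\sigma(t)x=p\},\qquad X_p^\sigma=\overline{C_p^\sigma},\qquad d_\sigma(p)=\dim C_p^\sigma .$$

**Theorem B.** *Assume the following.*

**(H1)** *For every generic $\sigma$ and every $p\in X^T$, the variety $X_p^\sigma$ has rational singularities, and each fixed point $q\neq p$ in $X_p^\sigma$ satisfies $d_\sigma(q)<d_\sigma(p)$.*

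**(H2)** *For every subtorus $T'\subset T$ of codimension one, each component of $X^{T'}$ is a point or a product of projective spaces.*

*Fix a generic $\sigma$, and number the fixed points so that $d_\sigma(p_1)\ge\dots\ge d_\sigma(p_N)$. Then $D(X)$ has a full exceptional collection $(E_N,\dots,E_1)$ of $T$-equivariant objects. For each $i$, the objects $E_1,\dots,E_i$ generate the same subcategory as the structure sheaves of $X^\sigma_{p_1},\dots,X^\sigma_{p_i}$.*

The idea is as follows. We orthogonalize the structure sheaves of the cell closures, and show that the endomorphisms of the resulting objects have $\sigma$-weights $\le0$. A wall-crossing argument shows that $-\sigma$ produces the same objects. So all the weights are zero, and this leaves only scalars.

The weight estimates follow Teleman [Te] and the window theory of [HL, BFK]. The passage through walls is modelled on the stable envelopes of Maulik and Okounkov [MO]. The objects $E_i$ are complexes, and we do not claim that they are vector bundles.

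The first part of Dubrovin's conjecture predicts that a full exceptional collection exists exactly when big quantum cohomology is generically semisimple. Semisimplicity for $G/P$ was proved in types A and C by Iritani and Koto [IK], and in general, together with convergence, by Li, Liu, Yu and Zhang [LLYZ]. We add the following complement, with semisimplicity meant in the formal sense.

**Theorem C.** *Let $X$ be a smooth projective variety whose class in the Grothendieck ring of varieties is a polynomial in $\mathbb L=[\mathbb A^1]$. Then its big quantum cohomology is generically semisimple. Hence every smooth Schubert variety has both a full exceptional collection and generically semisimple big quantum cohomology.*

The first assertion is a short consequence of the decomposition theorems of [Ir, IK]. It uses the additivity principle behind the theory of atoms [KKPY], and is independent of the rest of the paper.

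## 2. Weights

Let $D_T(X)$ be the equivariant derived category. For $E,F\in D_T(X)$, the ordinary complex $\operatorname{RHom}(E,F)$ is a graded $T$-module, whose invariants compute morphisms in $D_T(X)$. The *weights of $K$ at* a fixed point $x$ are the weights of the derived fibre $K|_x$.

Let $\mathbb G_m$ act on a smooth connected projective variety $S$. For a component $\Phi$ of the fixed locus, let $S_\Phi$ be the set of points whose limit as $t\to0$ lies in $\Phi$. Let $N^+$ and $N^-$ be the parts of $TS|_\Phi$ of positive and negative weight. We use these facts from [BB]:

* $S_\Phi$ is smooth and locally closed, and the limit map $\rho:S_\Phi\to\Phi$ is an affine-space bundle.
* The normal bundle of $\Phi$ in $S_\Phi$ is $N^+$. The normal bundle of $S_\Phi$ in $S$ restricts to $N^-$ on $\Phi$.
* The components can be numbered so that each $\bigcup_{j\ge i}S_{\Phi_j}$ is closed.

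Let $\eta_\Phi\ge0$ be minus the weight of $\det N^-$. It vanishes only for the open stratum. For an equivariant complex $K$, the complex $R\Gamma(S,K)$ is an iterated extension of the local cohomology complexes $R\Gamma_{S_\Phi}(K)$.

**Lemma 2.1.** *If $K$ has weights $\le m$ at all points of $\Phi$, then $R\Gamma_{S_\Phi}(K)$ has weights $\le m-\eta_\Phi$. If $\Phi$ is a point, the part of weight $m-\eta_\Phi$ is, up to shift, the part of weight $m$ of $K|_\Phi$.*

*Proof.* Filter local cohomology by the order of the pole along $S_\Phi$, and then by powers of the ideal of $\Phi$ in $S_\Phi$. The graded pieces are shifts of
$$R\Gamma\big(\Phi,\ K|_\Phi\otimes\det N^-\otimes\operatorname{Sym}^aN^-\otimes\operatorname{Sym}^b(N^+)^\vee\big),\qquad a,b\ge0 .$$
Both $N^-$ and $(N^+)^\vee$ have negative weights. So the filtration is finite in each weight, and the piece indexed by $(a,b)$ has weights $\le m-\eta_\Phi-a-b$. ∎

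Now let $X$ and $T$ be as in the introduction.

**Lemma 2.2 (upper bound).** *Let $\Sigma\subset X$ be an irreducible closed $T$-stable subvariety with rational singularities. Let $\tau$ be any cocharacter, $\Phi$ a component of $X^\tau$, and $x\in\Phi$. Then the $\tau$-weights of $\mathcal O_\Sigma$ at $x$ are $\le\eta_\Phi$. They are $<\eta_\Phi$ unless the generic point of $\Sigma$ lies in $X_\Phi$.*

*Proof.* Let $\pi:S\to\Sigma\subset X$ be an equivariant projective resolution. Since $\pi_*\mathcal O_S=\mathcal O_\Sigma$, the projection formula gives
$$\mathcal O_\Sigma|_x=R\Gamma(S,\pi^*\mathcal O_x).$$
The fibre of $\pi^*\mathcal O_x$ at a fixed point $y$ is zero unless $\pi(y)=x$. In that case it is $\Lambda^\bullet T_x^\vee X$, which has weights $\le\eta_\Phi$.

By Lemma 2.1, a fixed component $\Psi\subset S$ contributes only if it meets $\pi^{-1}(x)$, and then it contributes weights $\le\eta_\Phi-\eta_\Psi$. Such a component maps into $\Phi$. If $\eta_\Psi=0$, then $S_\Psi$ is open, so the generic point of $\Sigma$ lies in $X_\Phi$. ∎

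For the rest of this section assume (H1) and fix a generic $\sigma$. Put $\mathcal P_p^\sigma=\mathcal O_{X_p^\sigma}$, with its natural linearization. We omit $\sigma$ when it is clear.

**Lemma 2.3 (lower bound).** *Let $q\in X_p$ be a fixed point. Every $T$-weight of $\mathcal P_p$ at $q$ is a sum, possibly empty, of $\sigma$-positive weights of $T_q^\vee X$. The part of $\sigma$-weight zero is one-dimensional.*

*Proof.* Let $R=C_q^{-\sigma}$ be the opposite cell. It is an affine space of codimension $d(q)$, and its coordinates have the $\sigma$-positive weights of $T_q^\vee X$.

We first show, by induction on $d(r)$, that
$$\dim(C_r\cap R)\le d(r)-d(q)\qquad\text{for all }r\in X^T, \tag{1}$$
where a negative bound means that the intersection is empty. For $r=q$ the intersection is $\{q\}$.

For $r\ne q$, let $K$ be an irreducible component of $C_r\cap R$, and let $\overline K$ be its closure in $R$. Then $K$ is affine and open in $\overline K$. It is $\sigma$-stable, so $q\in\overline K\setminus K$. The complement of a dense affine open subset has pure codimension one, so $\dim(\overline K\setminus K)=\dim K-1$. This complement lies in $X_r\setminus C_r$. By (H1), it is covered by cells of dimension less than $d(r)$. The induction hypothesis now gives (1).

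By (1) and (H1), the intersection $X_p\cap R$ has dimension at most $d(p)-d(q)$. The variety $X_p$ is Cohen–Macaulay, so local equations of $R$ form a regular sequence on it. Hence the derived restriction $\mathcal P_p|_R$ is the sheaf $\mathcal O_{X_p\cap R}$. This is the quotient of the polynomial ring $\mathbb C[R]$ by a proper $T$-stable ideal. Its minimal graded free resolution computes $\mathcal P_p|_q$ and gives both assertions. ∎

**Proposition 2.4.** *The complex $\operatorname{RHom}(\mathcal P_p,\mathcal P_q)$ has $\sigma$-weights $\le0$. Its part of weight zero vanishes if $q\notin X_p$, and is one-dimensional if $q=p$.*

*Proof.* Put $K=\mathcal P_p^\vee\otimes\mathcal P_q$. By Lemmas 2.2 and 2.3, $K$ has weights $<\eta_r$ at each fixed point $r\ne q$, and weights $\le\eta_q$ at $q$. By Lemma 2.1, $R\Gamma(X,K)$ has weights $\le0$, and its part of weight zero is a shift of the part of weight $\eta_q$ of $K|_q$.

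If $q\notin X_p$, then $K|_q=0$. If $q=p$, then $\mathcal P_p|_p$ is the exterior algebra of the conormal space of $C_p$. Its parts of weight $0$ and of weight $\eta_p$ are both one-dimensional, which proves the last claim. ∎

## 3. Proof of Theorem B

We will use the following observation, which needs neither (H1) nor (H2).

**(∗)** *The variety $X_p^\sigma$ is the only irreducible closed $T$-stable subvariety of $X$ that is smooth at $p$ and has as tangent space the $\sigma$-positive part of $T_pX$.*

Indeed, a neighbourhood of $p$ in such a subvariety is contained in $C_p^\sigma$ and has the same dimension. In particular, $X_p^\sigma$ depends only on the chamber of $\sigma$.

Now assume (H1) and (H2). Let $\mathcal A_c^\sigma\subset D_T(X)$ be the triangulated subcategory generated by the objects $\mathcal P_p^\sigma\otimes\chi$, where $\operatorname{codim}X_p^\sigma\le c$ and $\chi$ is any character of $T$. We write $E\equiv F \bmod\mathcal A$ if $E$ and $F$ are joined by a zigzag of morphisms whose cones lie in $\mathcal A$.

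**Proposition 3.1 (wall-crossing).** *The category $\mathcal A_c=\mathcal A_c^\sigma$ does not depend on the generic cocharacter $\sigma$. For generic $\sigma,\sigma'$ there are a permutation $p\mapsto p'$ of $X^T$ and characters $\chi_p$ such that $X_p^\sigma$ and $X_{p'}^{\sigma'}$ have the same codimension $c$, and*
$$\mathcal P_p^\sigma\equiv\mathcal P_{p'}^{\sigma'}\otimes\chi_p \mod\mathcal A_{c-1}.$$

*Proof.* The assertion is transitive. So we may assume that the chambers of $\sigma$ and $\sigma'$ share a facet. Choose a cocharacter $\tau$ in this facet that lies on only one hyperplane. Let $T'$ be the corresponding subtorus of codimension one. Comparing tangent spaces at the $T$-fixed points gives $X^\tau=X^{T'}$.

Number the components $\Phi_j$ of $X^\tau$ as in §2, and fix one of them, $\Phi=\Phi_i$. We construct the permutation on $\Phi^T$. Let
$$X^\circ=X\setminus\bigcup_{j>i}X_{\Phi_j},$$
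and let $\iota:X_\Phi\to X^\circ$ be the closed embedding.

For $p\in\Phi^T$, let $\Lambda_p^\sigma$ be the closure of the $\sigma$-cell of $p$ in $\Phi$. A weight of $T_pX$ that is nonzero on $\tau$ has the same sign on $\sigma$. So (∗) shows that $X_p^\sigma$ is the closure of $\rho^{-1}(\Lambda_p^\sigma)$. Therefore
$$\mathcal P_p^\sigma|_{X^\circ}=\iota_*\rho^*\mathcal O_{\Lambda_p^\sigma},\qquad \operatorname{codim}_XX_p^\sigma=\operatorname{codim}_XX_\Phi+\operatorname{codim}_\Phi\Lambda_p^\sigma. \tag{2}$$
The same holds for $\sigma'$.

*Step 1: a window.* Let $\mathcal W\subset D_T(X)$ consist of the objects whose $\tau$-weights along $\Phi_j$ lie in $[0,\eta_{\Phi_j})$ for all $j>i$. For $E,F\in\mathcal W$ and $j>i$, Lemma 2.1 shows that $R\Gamma_{X_{\Phi_j}}(E^\vee\otimes F)$ has strictly negative $\tau$-weights. It therefore has no $T$-invariants. So restriction $\mathcal W\to D_T(X^\circ)$ is fully faithful.

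For $p\in\Phi^T$, both $\mathcal P_p^\sigma$ and $\mathcal P_p^{\sigma'}$ lie in $\mathcal W$. The strict upper bound is Lemma 2.2. The lower bound holds at $T$-fixed points by Lemma 2.3, because $\tau$ lies in the closures of both chambers. It then holds on all of $\Phi_j$: the part of negative weight has closed $T$-stable support containing no fixed point, so it is zero.

*Step 2: the comparison on $\Phi$.* By (H2), write $\Phi=\prod_a\mathbb P^{m_a}$. The torus acts diagonally on each factor. Linearize the hyperplane bundles so that $\tau$ acts trivially on them.

Each $\Lambda_p^\sigma$ is a product of coordinate subspaces. Taking the tuple $\mathbf j=(j_a)$ of their codimensions identifies $\Phi^T$ with $\prod_a\{0,\dots,m_a\}$. Define $p'$ by requiring that $\Lambda_{p'}^{\sigma'}$ have the same tuple as $\Lambda_p^\sigma$.

In the rest of the proof, all characters are trivial on $\tau$. Let $\mathcal B_e\subset D_T(\Phi)$ be generated by the line bundles $\mathcal O(-\mathbf j)\otimes\chi$ with $0\le j_a\le m_a$ and $|\mathbf j|\le e$. The Koszul resolution gives, for some $\chi$,
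$$\mathcal O_{\Lambda_p^\sigma}\equiv\mathcal O(-\mathbf j)\otimes\chi\,[\,|\mathbf j|\,]\mod\mathcal B_{|\mathbf j|-1},$$
and similarly for $\sigma'$. By induction, $\mathcal B_e$ is generated by the character twists of the sheaves $\mathcal O_{\Lambda_p^\sigma}$ of codimension $\le e$, and also by those of the sheaves $\mathcal O_{\Lambda_p^{\sigma'}}$ of codimension $\le e$. Moreover,
$$\mathcal O_{\Lambda_p^\sigma}\equiv\mathcal O_{\Lambda_{p'}^{\sigma'}}\otimes\chi_p\mod\mathcal B_{|\mathbf j|-1}.$$

*Step 3: transport to $X$.* By (2) and Step 1, the functor $\iota_*\rho^*$ sends $\bigcup_e\mathcal B_e$ into the essential image of $\mathcal W$. It therefore lifts to an exact functor $\bigcup_e\mathcal B_e\to\mathcal W$. This lift sends $\mathcal O_{\Lambda_p^\sigma}\otimes\chi$ to $\mathcal P_p^\sigma\otimes\chi$, and does the same for $\sigma'$. Apply it to the conclusions of Step 2, and let $\Phi$ vary. The codimension formula in (2) gives the proposition. ∎

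### Construction of the collection

Put $\mathcal P_i=\mathcal P_{p_i}^\sigma$. Apply Proposition 3.1 with $\sigma'=-\sigma$, and put $\mathcal P_i'=\mathcal P_{p_i'}^{-\sigma}$. Both sequences are ordered by non-decreasing codimension.

Let $\mathcal G_i\subset D_T(X)$ be generated by all character twists of $\mathcal P_1,\dots,\mathcal P_i$. By Proposition 3.1, it is also generated by the twists of $\mathcal P_1',\dots,\mathcal P_i'$, and
$$\mathcal P_i\equiv\mathcal P_i'\otimes\chi_i\mod\mathcal G_{i-1}. \tag{3}$$

Let $\mathcal N_i\subset\mathcal G_i$ be generated by the objects $\mathcal P_l\otimes\chi$ with $l\le i$ and $\langle\sigma,\chi\rangle\le0$. By (H1), we have $p_l\notin X_{p_i}^\sigma$ for $l<i$. So Proposition 2.4 gives:
$$\operatorname{RHom}(\mathcal P_i,F)\text{ has $\sigma$-weights }\le0\text{ for }F\in\mathcal N_N,\text{ and }<0\text{ for }F\in\mathcal N_{i-1}. \tag{4}$$

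We construct by induction objects $E_i\in D_T(X)$ such that:

1. there is a morphism $\mathcal P_i\to E_i$ with cone in $\mathcal N_{i-1}$;
2. $\operatorname{RHom}(\mathcal P_l,E_i)=0$ for $l<i$;
3. $E_i$ is exceptional in $D(X)$.

At the same time we construct objects $E_i'$ with the same properties for $-\sigma$ and the sequence $\mathcal P_i'$.

Suppose this has been done for all indices below $i$. Put $F_0=\mathcal P_i$, and for $1\le j<i$ define the equivariant object
$$F_j=\operatorname{Cone}\big(\operatorname{RHom}(E_j,F_{j-1})\otimes E_j\to F_{j-1}\big). \tag{5}$$
Properties 1–3 for $E_j$ show, by induction on $j$, that $\operatorname{RHom}(\mathcal P_l,F_j)=0$ for $l\le j$. Consequently
$$\operatorname{RHom}(E_j,F_{j-1})=\operatorname{RHom}(\mathcal P_j,F_{j-1}).$$
If the cone of $\mathcal P_i\to F_{j-1}$ lies in $\mathcal N_{j-1}$, this complex has weights $\le0$ by (4). Then the cone of $\mathcal P_i\to F_j$ lies in $\mathcal N_j$. So $E_i=F_{i-1}$ satisfies properties 1 and 2. Define $E_i'$ in the same way.

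By properties 1 and 2,
$$\operatorname{RHom}(E_i,E_i)=\operatorname{RHom}(\mathcal P_i,E_i).$$
By (4) and Proposition 2.4, this complex has $\sigma$-weights $\le0$, and its part of weight zero is one-dimensional. By the same argument for $-\sigma$, the complex $\operatorname{RHom}(E_i',E_i')$ has $\sigma$-weights $\ge0$.

By (3), the objects $E_i$ and $E_i'\otimes\chi_i$ are isomorphic in the Verdier quotient $D_T(X)/\mathcal G_{i-1}$. Both lie in the right orthogonal of $\mathcal G_{i-1}$, on which the quotient functor is fully faithful. So they are isomorphic in $D_T(X)$, and their endomorphism complexes are isomorphic as $T$-modules. All $\sigma$-weights of $\operatorname{RHom}(E_i,E_i)$ are therefore zero, and $\operatorname{RHom}(E_i,E_i)=\mathbb C\cdot\mathrm{id}$. This proves property 3 and completes the induction.

### Fullness

Let $F_0$ be any object of $D_T(X)$, and apply (5) for $j=1,\dots,N$. The result $F_N$ is equivariant and satisfies $\operatorname{RHom}(\mathcal P_p,F_N)=0$ for all $p$.

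Suppose that $F_N\ne0$. Its support is closed and $T$-stable. Choose a fixed point $p$ in it with $d_\sigma(p)$ minimal. By (H1), $p$ is the only fixed point of $X_p\cap\operatorname{Supp}F_N$. A nontrivial $\sigma$-orbit in $X$ has two distinct limit points, so this intersection is $\{p\}$. Thus $\mathcal P_p^\vee\otimes F_N$ is a nonzero complex supported at one point. It has nonzero cohomology, which is a contradiction.

So the admissible subcategory of $D(X)$ generated by the $E_i$ contains all equivariant objects. In particular, it contains all powers of an ample line bundle. Its orthogonal is therefore zero. This proves Theorem B. ∎

## 4. Flag varieties and odd symplectic Grassmannians

**Corollary 4.1** (first proved in [SvdK]). *Every complex flag variety $G/P$ has a full exceptional collection.*

*Proof.* Take a maximal torus. The cell closures are Schubert varieties. They have rational singularities [BK, §3.4], and their boundaries are unions of smaller cells. The fixed components of a subtorus of codimension one are flag varieties of its centralizer, so they are points or projective lines. ∎

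Now let $F$ be a symplectic space of dimension $2n$, and extend its form $\omega$ to $V=F\oplus\mathbb Ce$ with kernel $\mathbb Ce$. Let $X=\mathrm{IGr}(k,V)$ with $1\le k\le n$. (For $k=n+1$ one obtains the Lagrangian Grassmannian of $F$.) By [Mi, Proposition 4.1], $X$ is smooth, and is the transversal zero locus of $\omega$ in $\mathrm{Gr}(k,V)$. So at $L\in X$ there is an exact sequence
$$0\to T_LX\to\operatorname{Hom}(L,V/L)\to\Lambda^2L^\vee\to0. \tag{6}$$

Let $\mathbb G_m$ act by scaling $e$, and let $B$ be a Borel subgroup of $\mathrm{Sp}(F)$. The next proof follows the method of Kempf and Ramanathan [KR].

**Lemma 4.2.** *Every irreducible closed $B\times\mathbb G_m$-stable subvariety $\Sigma\subset X$ has rational singularities.*

*Proof.* Consider the disjoint subvarieties
$$Y=\{L\subset F\}=\mathrm{IGr}(k,F),\qquad Z=\{L\ni e\}\cong\mathrm{IGr}(k-1,F).$$
If $\Sigma$ lies in one of them, it is a Schubert variety. Assume that it does not.

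A point of $X\setminus Z$ is the graph of a linear form on an isotropic $k$-space $A'\subset F$. So $X\setminus Z$ is a vector bundle over $Y$ with fibre $A'^\vee$. A point of $X\setminus Y$ has the form $A+\mathbb C(e+f)$, with $A\subset F$ isotropic of dimension $k-1$ and $f\in A^\perp/A$. So $X\setminus Y$ is a vector bundle over $Z$ with fibre $A^\perp/A$.

These two open sets cover $X$. Let $N\to S$ be either of them. The group $\mathbb G_m$ acts on $N$ by homotheties, and $\mathbb P(N)$ is the flag variety $M=\{A\subset A'\}$ of $\mathrm{Sp}(F)$. Write $q:M\to S$ for the projection and $\mathcal L=\mathcal O_{\mathbb P(N)}(1)$.

The blow-up of the zero section is $\pi:\operatorname{Tot}(\mathcal L^{-1})\to N$. The strict transform $\widetilde\Sigma$ of $\Sigma\cap N$ is $B\times\mathbb G_m$-stable. It is therefore the total space of $\mathcal L^{-1}$ over a Schubert variety $M'\subset M$, and so it has rational singularities.

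A globally generated line bundle on $M$ has no higher cohomology on $M'$, and its sections on $M'$ extend to $M$ [BK, Theorem 3.1.1]. Apply this to $\mathcal L^m$ tensored with pullbacks of sufficiently ample line bundles on $S$. For every $m\ge0$ we obtain
$$R^{>0}q_*(\mathcal L^m|_{M'})=0,\qquad \operatorname{Sym}^mN^\vee\twoheadrightarrow R^0q_*(\mathcal L^m|_{M'}).$$
Summing over $m$ gives $\pi_*\mathcal O_{\widetilde\Sigma}=\mathcal O_{\Sigma\cap N}$. Since $\widetilde\Sigma\to\Sigma\cap N$ is proper and birational, the lemma follows. ∎

**Theorem 4.3.** *The action of a maximal torus $T\subset\mathrm{Sp}(F)$ on $X=\mathrm{IGr}(k,2n+1)$ satisfies (H1) and (H2). Hence $X$ has a full exceptional collection.*

Note that $T$ has rank $n$: it does not contain the group that scales $e$.

*Proof.* Choose a basis $v_1,\dots,v_{2n+1}$ of $V$ with weights
$$\varepsilon_1,\dots,\varepsilon_n,\,0,\,-\varepsilon_n,\dots,-\varepsilon_1 .$$
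The fixed points are the coordinate subspaces $L_I$ for which $I$ is *admissible*: no two distinct elements of $I$ have sum $2n+2$.

*(H2).* For a subtorus $T'$ of codimension one, a fixed subspace is a direct sum of subspaces of the $T'$-weight spaces. These weight spaces are all lines, except in two cases.

* If $T'=\ker\varepsilon_i$, there is one three-dimensional weight space, on which $\omega$ has rank two. Its isotropic lines form $\mathbb P^2$, and its isotropic planes form $\mathbb P^1$.
* If $T'=\ker(\varepsilon_i\pm\varepsilon_j)$, there are two isotropic weight planes, dual to each other. Pairs of mutually orthogonal subspaces of these planes form points and copies of $\mathbb P^1$.

*(H1).* Each $X_p^\sigma$ is stable under $\mathbb G_m$ and under a Borel subgroup of $\mathrm{Sp}(F)$. So it has rational singularities by Lemma 4.2.

By (∗) and Weyl group symmetry, we may assume that the $\sigma$-weights of $v_1,\dots,v_{2n+1}$ strictly decrease. Let $\theta(x)$ equal $0,\frac12,1$ for $x<0$, $x=0$, $x>0$ respectively. For any subset $I=\{i_1<\dots<i_k\}$ put
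$$\delta(I)=\sum_a(i_a-a)-\sum_{a<b}\theta(i_a+i_b-2n-2).$$
Counting positive weights in (6) gives $d_\sigma(L_I)=\delta(I)$ for admissible $I$.

Suppose that we replace an element $i$ of a subset $J$ by $i+1\notin J$. Then $\delta$ increases by
$$1-\tfrac12\,\#\big(\{2n+1-i,\ 2n+2-i\}\cap(J\setminus\{i\})\big).$$
This is always $\ge0$, and it is $>0$ if $J$ is admissible.

Now let $L_J\ne L_I$ lie in the closure of the cell of $L_I$. The same is then true in $\mathrm{Gr}(k,V)$, so $J\le I$ componentwise. Hence $I$ is obtained from $J$ by a sequence of such replacements. The first one strictly increases $\delta$, so $\delta(J)<\delta(I)$. ∎

## 5. A ninefold

One more variety occurs in the classification of smooth Schubert varieties, and we treat it directly. Let $V_2$ and $V_3$ be the second and third fundamental representations of $\mathrm{Spin}_7$, with highest weight vectors $v_2$ and $v_3$. In this section
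$$X=X_9=\overline{\mathrm{Spin}_7\cdot[v_2+v_3]}\subset\mathbb P(V_2\oplus V_3).$$
This is Pasquier's smooth horospherical variety $(B_3,\alpha_2,\alpha_3)$ [Pa].

### Geometry

The closed orbits are $Y=\mathrm{OGr}(2,7)\subset\mathbb P(V_2)$, of codimension two, and $Z=\mathrm{OGr}(3,7)\cong Q^6\subset\mathbb P(V_3)$. Let $H$ and $h$ be the hyperplane classes of $X$ and $Z$. Let $U$ be the tautological bundle of rank three on $Z$, so that $\det U=\mathcal O(-2h)$.

Projection from $\mathbb P(V_2)$ identifies the blow-up $\pi:\widetilde X\to X$ along $Y$ with the $\mathbb P^3$-bundle of lines
$$p:\widetilde X=\mathbb P_Z(\mathcal E)\to Z,\qquad\mathcal E=\mathcal O(-h)\oplus\Lambda^2U,\qquad\mathcal E^\vee=\mathcal O(h)\oplus U(2h)$$
(see also [GPPS]). The exceptional divisor is $\Delta=\mathbb P_Z(\Lambda^2U)$, of class $H-h$. Hence $K_{\widetilde X}=-4H-h$ and $K_X=-5H$. On $\widetilde X$ we omit $p^*$ and write $F(a,b)=F(aH+bh)$.

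Since $K_Y=-4H$, we have $\det N_{Y/X}=\mathcal O(1)$. Also $H^2(X,\mathcal O(-1))=0$. The Serre construction gives a rank two bundle $\mathcal S$ with $\mathcal S^\vee=\mathcal S(1)$, and a section of $\mathcal S^\vee$ with zero scheme $Y$. Write $\mathcal S_m=\operatorname{Sym}^m\mathcal S$ and $\mathcal S_{-1}=0$, so that $\mathcal S_m^\vee=\mathcal S_m(m)$.

For $b\ge0$ we have $\pi_*\mathcal O(-b\Delta)=\mathcal I_Y^b$, and this ideal has the resolution $\mathcal S_{b-1}(-1)\to\mathcal S_b$. Together with Grothendieck duality for $\pi$, this gives two-term complexes
$$\pi_*\mathcal O(a,b)=[\mathcal S_{b-1}^\vee(a)\to\mathcal S_b^\vee(a)],\qquad
\pi_*\mathcal O(a,-1-b)=[\mathcal S_b(a-1)\to\mathcal S_{b-1}(a-1)]. \tag{7}$$

Twisting the tautological sequence of $\mathbb P_Z(\mathcal E)$ gives an exact sequence of vector bundles
$$0\to\mathcal O(-1,2)\to\mathcal V\to Q\to0,\qquad\mathcal V=\mathcal O(0,1)\oplus U^\vee,\qquad\det Q=\mathcal O(1,1). \tag{8}$$
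Define a sheaf $R$ by the first of the following exact sequences. The second then follows from (8).
$$0\to\mathcal O(-1,2)\to U^\vee\to R\to0,\qquad 0\to\mathcal O(0,1)\to Q\to R\to0. \tag{9}$$
The sheaf $R$ is locally free near $\Delta$, and $R|_\Delta$ is the pullback of the dual tautological bundle of $Y$. By Orlov's blow-up formula [Or], $R=\pi^*\mathcal R$ for some $\mathcal R\in D(X)$.

**Theorem 5.1.** *Let $\mathcal B=(\mathcal R(-1),\mathcal S_2,\mathcal S_1,\mathcal O)$. Then $(\mathcal B(-1),\mathcal B,\mathcal B(1),\mathcal B(2),\mathcal B(3))$ is a full exceptional collection on $X_9$.*

### Exceptionality

The following objects on $\widetilde X$ are acyclic, meaning that all their cohomology vanishes:

* $F(a,0)$ for $F\in D(Z)$ and $a=-1,-2,-3$;
* $\mathcal O(0,b)$ for $-5\le b\le-1$, and by Serre duality $\mathcal O(-4,b)$ for $0\le b\le4$;
* $U^\vee(0,-1)$ and $U^\vee(0,-2)$.

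The last item is Bott's theorem: the $\rho$-shifted weights are $(3,1,0)$ and $(\frac52,\frac12,-\frac12)$, and both are singular. Also,
$$R^\vee=[U\to\mathcal O(1,-2)]\ \text{ in degrees }0,1,\qquad\text{so}\qquad p_*R^\vee=\mathcal O(-h)[-1]. \tag{10}$$

We use two rules for $F\in D(X)$. By (7), the object $F\otimes\mathcal S_m^\vee(-t)$ is acyclic if $\pi^*F(-t,b)$ is acyclic for all $0\le b\le m$. By Serre duality, $F\otimes\mathcal S_m^\vee(-t)$ is acyclic if and only if $F^\vee\otimes\mathcal S_m^\vee(t-m-5)$ is.

**(i)** *$\mathcal S_m^\vee(-t)$ is acyclic for $0\le m\le4$ and $1\le t\le m+4$.*

The first rule covers $1\le t\le4$. Duality covers $m+1\le t\le m+4$.

**(ii)** *$\mathcal R\otimes\mathcal S_m^\vee(-t)$ is acyclic for $0\le m\le2$ and $1\le t\le5$.*

By (9), $R(-t,b)$ is acyclic for $t=1,2,3$ and $0\le b\le2$. By (10), $R^\vee(-t',b)$ is acyclic for $0\le b\le t'\le3$. Taking $t'=m+1$ and $t'=m$ gives the cases $t=4$ and $t=5$ by duality.

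**(iii)** *$\operatorname{RHom}(\mathcal R,\mathcal R(-t))$ equals $\mathbb C$ for $t=0$ and vanishes for $1\le t\le4$.*

By (9), it is the cone of a map
$$R\Gamma\big(R^\vee(-t-1,2)\big)\to R\Gamma\big(R^\vee\otimes U^\vee(-t,0)\big).$$
By (10), the target vanishes for $t=0,1,2$. The source is $\mathbb C[-1]$ for $t=0$ and vanishes for $t=1,2$. Duality covers $t=3,4$.

The Clebsch–Gordan formula gives
$$\operatorname{RHom}(\mathcal S_i(t),\mathcal S_j)=\bigoplus_{c=0}^{\min(i,j)}R\Gamma\big(\mathcal S^\vee_{i+j-2c}(c-j-t)\big).$$
Let $i,j\le2$. By (i), this vanishes for $1\le t\le4$. For $t=0$, it vanishes if $i<j$ and equals $\mathbb C$ if $i=j$.

By (ii), $\operatorname{RHom}(\mathcal S_m(t),\mathcal R(-1))=0$ for $0\le t\le4$. For $1\le t\le4$, the complex $\operatorname{RHom}(\mathcal R(t-1),\mathcal S_m)$ is Serre dual to $R\Gamma(\mathcal R\otimes\mathcal S_m^\vee(t-6))$, so it also vanishes by (ii). With (iii), this proves that the collection is exceptional.

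### Fullness

Call $F\in D(\widetilde X)$ *good* if $\pi_*F$ lies in the subcategory generated by the collection. Good objects form a thick triangulated subcategory. Since $\pi_*\pi^*=\mathrm{id}$, it suffices to show that every object is good. By (7) and (9), the following objects are good.

| object | range |
|---|---|
| $\mathcal O(a,b)$ with $-3\le b\le-1$ | $0\le a\le4$ |
| $\mathcal O(a,b)$ with $0\le b\le2$ | $-1\le a\le3-b$ |
| $R(a,0)$ | $-2\le a\le2$ |
| $R(a,-1)$ | $-1\le a\le3$ |
| $U^\vee(a,0)$ | $0\le a\le2$ |
| $U^\vee(a,-1)$ | $0\le a\le3$ |

Call $p^*D(Z)\otimes\mathcal O(a,0)$ *level $a$*. Levels $0,1,2,3$ generate $D(\widetilde X)$ [Or].

By [Ka], the category $D(Q^6)$ is generated by the two spinor bundles with $c_1=-2h$ together with any six consecutive line bundles that include $\mathcal O(-h)$ and $\mathcal O$. One spinor bundle $S_+$ is the tautological bundle of $\mathrm{OGr}_+(4,8)\cong Z$, an extension of $\mathcal O$ by $U$. The other is $S_+^\vee(-h)$ [Ot]. The trivial bundle $\mathcal O^{\oplus7}$ has a filtration with quotients $U,\mathcal O,U^\vee$. So in this generating set we may replace the spinor bundles by $U^\vee(-h)$ and either of $U$ and $U^\vee$.

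*Levels 0 and 1* are good by the table, using $-3\le b\le2$.

*Level 2.* It suffices to show that $\mathcal O(2,-4)$ is good. By (9), the bundle $Q(-1,-1)=\Lambda^2Q^\vee$ is good. From (8) we obtain the exact sequence
$$0\to Q(-1,-1)\to\Lambda^2\mathcal V^\vee\to\mathcal V^\vee(1,-2)\to\mathcal O(2,-4)\to0 .$$
Its middle terms lie in levels $0$ and $1$, which proves the claim.

*Level 3.* Use the Koszul complex
$$0\to\mathcal O(a-4,b+5)\to\Lambda^3\mathcal E^\vee(a-3,b)\to\Lambda^2\mathcal E^\vee(a-2,b)\to\mathcal E^\vee(a-1,b)\to\mathcal O(a,b)\to0 .$$
Taking $a=3$ and $b=-5,-4$ shows that $\mathcal O(3,-5)$ and $\mathcal O(3,-4)$ are good. So $\mathcal O(3,b)$ is good for $-5\le b\le0$. Taking $(a,b)=(4,-2)$ shows that $\mathcal E^\vee(3,-2)=\mathcal O(3,-1)\oplus U(3,0)$ is good. Since $U^\vee(3,-1)$ is also good, level 3 is good. This proves Theorem 5.1. ∎

## 6. Proof of Theorem A

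**Lemma 6.1.** *Let $f:\mathcal X\to S$ be a Zariski locally trivial fibration with fibre $F$, where all three varieties are smooth, connected and projective. If $S$ and $F$ have full exceptional collections, then so does $\mathcal X$.*

*Proof.* Let $E\in D(F)$ be exceptional. We first check that $g^*E\cong E$ for all $g\in\operatorname{Aut}^0(F)$. The complexes $\operatorname{RHom}(E,g^*E)$ are the fibres of a perfect complex on $\operatorname{Aut}^0(F)$, which is a line bundle near $g=1$. A local generator gives morphisms $E\to g^*E$ that are isomorphisms near $g=1$. So the elements $g$ with $g^*E\cong E$ form an open subgroup, which must be the whole group.

Trivialize $f$ over a finite cover by nonempty open sets $S_i$. After composing with constant automorphisms of $F$, we may assume that all trivializations agree over one point of $\bigcap S_i$. The intersections $S_i\cap S_j$ are connected, so the transition maps then take values in $\operatorname{Aut}^0(F)$. Thus $E$ defines an isomorphism class on each fibre of $f$.

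Let $E_{S_i}$ be the pullback of $E$ to $f^{-1}(S_i)$. Suppose that we have an object $\widetilde E$ over $S'=S_1\cup\dots\cup S_{i-1}$ that restricts to $E$ on every fibre. By base change,
$$L=f_*\mathcal Hom(E_{S_i},\widetilde E)$$
is a line bundle on $S'\cap S_i$, and $f^*L\otimes E_{S_i}\to\widetilde E$ is an isomorphism there. Since $S_i$ is smooth, $L$ extends to $S_i$. Complexes on two open sets can be glued along an isomorphism on the overlap. So $\widetilde E$ extends over $S'\cup S_i$. By induction we obtain $\widetilde E\in D(\mathcal X)$ restricting to $E$ on every fibre.

Apply this to each member of a full exceptional collection $(E_1,\dots,E_r)$ on $F$. The rest is as in [Sa, Theorem 3.1]. By base change, $f_*\mathcal Hom(\widetilde E_i,\widetilde E_j)$ is $\mathcal O_S$ for $i=j$ and zero for $i>j$. So the categories $f^*D(S)\otimes\widetilde E_i$ are semiorthogonal admissible copies of $D(S)$. An object right orthogonal to all of them restricts to zero on every fibre, and is therefore zero. ∎

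We now use two known structure theorems.

* Richmond and Slofstra [RS, Corollary 3.7]: every smooth Schubert variety in $G/P$ is the top of a tower of Zariski locally trivial fibrations of smooth Schubert varieties, ending in a point. Each fibre is a smooth Schubert variety in a flag variety of Picard number one.
* Hong and Mok [HM, Proposition 3.7], and Hong and Kwon [HK, Theorem 1.3] (see also [RS, Theorem 3.8]): a smooth Schubert variety in a flag variety of Picard number one is isomorphic to a rational homogeneous variety, an odd symplectic Grassmannian, or $X_9$.

Each fibre in the tower has a full exceptional collection, by Corollary 4.1, Theorem 4.3 or Theorem 5.1. Lemma 6.1 now gives Theorem A. ∎

## 7. Proof of Theorem C

For a smooth connected projective variety $Y$, consider the big quantum product on $H^{\mathrm{even}}(Y)$. Take curve classes modulo torsion and set the odd parameters to zero, so that the coefficient ring is a domain. Let $s(Y)$ be the rank, over its fraction field, of the trace form
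$$(\alpha,\beta)\mapsto\operatorname{Tr}\big((\alpha\star\beta)\star\big).$$
The algebra is generically semisimple exactly when $s(Y)=\dim H^{\mathrm{even}}(Y)$. Extend $s$ additively to disjoint unions.

Let $Z\subset Y$ be smooth of codimension $r\ge2$, and let $N$ be a vector bundle of rank $r$ on $Y$. By [Ir, Theorem 1.1, Corollary 1.2 and §5] and [IK, Theorem 1.7 and Corollary 1.8], there are ring isomorphisms
$$QH(\mathrm{Bl}_ZY)\cong QH(Y)\oplus QH(Z)^{\oplus(r-1)},\qquad QH(\mathbb P(N))\cong QH(Y)^{\oplus r}. \tag{11}$$
They hold after an invertible, parity-preserving change of formal coordinates. They are defined over a ring $\mathbb C(\!(q^{-1/e})\!)[\![Q]\!]$, for a suitable integer $e$, which contains the Novikov ring of the left side. Here $Q$ is the Novikov variable of $Y$.

In a summand $QH(Y')$ on the right, where $\iota:Y'\to Y$ is the inclusion of $Y$ or $Z$, two substitutions are made. The Novikov monomial of a class $d$ becomes $Q^{\iota_*d}$ times a power of $q$. The parameter becomes $t^\circ+t$, where $t^\circ$ is defined over the base ring and $t$ is part of the new coordinate system.

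These substitutions preserve the rank of the trace form. By the divisor equation and the dimension constraint, a minor of that form can be written as
$$\sum_dQ_{Y'}^d\,e^{t_2\cdot d}f_d(t_{\ge4}).$$
Here $t_2$ is the component of $t$ in $H^2$, and each $f_d$ is a polynomial in the components of degree $\ge4$. Suppose that the minor is nonzero. Fix an ample class on $Y$, and take the finitely many $d$ of least degree with $f_d\neq0$. After substitution, the part of least degree in $Q$ is a sum of the functions $e^{t_2\cdot d}$ with coefficients that are nonzero polynomials in $t_{\ge4}$. Distinct exponentials are linearly independent, so the minor stays nonzero.

Thus (11) gives
$$s(\mathrm{Bl}_ZY)=s(Y)+(r-1)s(Z),\qquad s(\mathbb P(N))=r\,s(Y).$$
In particular,
$$s(\mathrm{Bl}_ZY)-s(\mathbb P(N_{Z/Y}))=s(Y)-s(Z).$$
These are the defining relations in Bittner's presentation of the Grothendieck group of varieties [Bi, Theorem 3.1]. So $s$ extends to a homomorphism from that group to $\mathbb Z$.

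Since $s(\mathbb P^m)=m+1$, we have $s(\mathbb L^m)=1$ for all $m$. If $[X]=\sum a_m\mathbb L^m$, the Hodge–Deligne polynomial shows that $X$ has no odd cohomology and that $\dim H^*(X)=\sum a_m$. This equals $s(X)$, which proves semisimplicity.

A Schubert variety is a disjoint union of affine spaces. So the last assertion of Theorem C follows from this and Theorem A. ∎
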